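# Borel Anosov Free Products and Transverse Circles in Flag Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sambarino asked whether every Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ is virtually a free group or a surface group. Dey proved that this is so for $d\equiv 2,\dots,6 \bmod 8$. We prove that it fails for all sufficiently large $d\equiv0,\pm1 \bmod 8$. Thus, for full flags in high dimension, the Evans–Riestenberg classification by transverse circles is also a classification by Anosov subgroups. The construction gives non-Hitchin Borel Anosov surface groups in every large even dimension. We also find, for every $d$, the largest dimension of a transverse sphere in $\mathrm{Flag}(\mathbb R^d)$.

## 1 Introduction

Two full flags $F,F'$ in $\mathbb R^d$ are *transverse* if $F^i\oplus F'^{\,d-i}=\mathbb R^d$ for all $i$. A set of pairwise transverse flags is *maximally transverse* if no flag can be added to it, and *locally maximally transverse* if no nearby flag can be added. The limit set of a Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ is a transverse copy of its Gromov boundary [Lab06, GW12]. Transverse sets therefore bear on the following problem.

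**Question 1.1** (Sambarino). Must a Borel Anosov subgroup of $\mathrm{SL}(d,\mathbb R)$ be virtually free or virtually a surface group?

The answer is yes for $d=3,4$ by Canary–Tsouvalas [CT20], for $d\equiv2 \bmod 4$ by Tsouvalas [Tso20], and for $d\equiv 2,\dots,6 \bmod 8$ by Dey [Dey25]. Dey shows that in these dimensions transverse circles are locally maximally transverse.

The main theorem of Evans–Riestenberg [ER25] classifies the flag manifolds of split groups with this last property. In $\mathrm{Flag}(\mathbb R^d)$ it fails for $d\equiv 0,\pm1 \bmod 8$, where they build transverse spheres from spinors. They also show that the circles in their basic spheres are not limit sets, so Question 1.1 stayed open in these dimensions. Kassel–Nolte [KN] have since found positive answers for further groups and corrected the $E_7$ entry of the classification, which we do not use. To our knowledge, no counterexample was known in any dimension.

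### 1.1 Main Results

Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least $2$.

**Theorem 1.2.** *For all sufficiently large $d\equiv0,\pm1\bmod 8$:*

*(a) there is a Borel Anosov representation $\Gamma\to \mathrm{SL}(d,\mathbb R)$ whose limit circle is not maximally transverse;*

*(b) $\mathrm{SL}(d,\mathbb R)$ has a Borel Anosov subgroup isomorphic to a free product of two closed surface groups.*

The group in (b) has infinitely many ends and cohomological dimension $2$, so it answers Question 1.1 negatively. We do not compute the threshold on $d$, and the method does not reach small dimensions such as $7,8,9$.

The first stage of the proof gives the following.

**Theorem 1.3.** *For every sufficiently large even $d$, there is a Borel Anosov representation $\Gamma\to\mathrm{SL}(d,\mathbb R)$ that is not Hitchin.*

In even dimensions, such representations were known only for $6\mid d$, by Yao–Zhang [YZ26].

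Our next result holds in every dimension and answers a question of [ER25]. Let $\rho$ be the Radon–Hurwitz function, and put
$$\mathfrak n(d)=\max\{2,\ \rho(\lfloor d/2\rfloor),\ \rho(\lceil d/2\rceil)\}-1.$$

**Theorem 1.4.** *For $d\ge2$, the largest dimension of a transverse sphere in $\mathrm{Flag}(\mathbb R^d)$ is $\mathfrak n(d)$. Every transverse sphere of this dimension is maximally transverse.*

Together these results strengthen the classification for full flags.

**Corollary 1.5.** *For all sufficiently large $d$, the following are equivalent.*

*(a) $d\equiv2,\dots,6\bmod 8$.*

*(b) Transverse circles in $\mathrm{Flag}(\mathbb R^d)$ are locally maximally transverse.*

*(c) Transverse circles in $\mathrm{Flag}(\mathbb R^d)$ are maximally transverse.*

*(d) Limit circles of Borel Anosov surface subgroups of $\mathrm{SL}(d,\mathbb R)$ are maximally transverse.*

*(e) Question 1.1 has a positive answer.*

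*Proof.* The equivalence (a)⇔(b) and the implication (a)⇒(e) are in [Dey25, ER25]. Theorem 1.4 gives (a)⇒(c), and (c)⇒(d) is clear. By Theorem 1.2, each of (d) and (e) implies (a). ∎

### 1.2 Curvature, Oscillation, and Quaternions

The eigenvalues of the Fuchsian representation $\mathbb R^2\otimes\mathrm{Sym}^n\mathbb R^2$, apart from the extreme ones, come in equal pairs. Slowing down the connection on the first factor separates them, but creates curvature. For large $n$ we cancel this curvature with the square of a closed $1$-form. That form oscillates so quickly that transport along geodesics hardly sees it.

Cancelling a defect with the square of a fast oscillation goes back to Nash [Nas54]. Separating eigenvalues by a second-order effect is also the mechanism of [YZ26], where a deformation in $\mathrm{SL}(3,\mathbb R)$ due to Bronstein–Davalo is tensored with a symmetric power.

We then sum many of the resulting representations and construct one flag transverse to the whole limit circle. As in [ER25], the required minors are nonzero because a positive definite matrix plus a skew one is invertible.

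### 1.3 Structure of the paper

Section 2 fixes notation. Section 3 builds the oscillating forms, and Section 4 uses them to prove Theorem 1.3. Section 5 contains the linear algebra needed for Theorem 1.2, which is proved in Section 6. Section 7 proves Theorem 1.4 and is independent of the rest.

## 2 Preliminaries

### 2.1 Forms and Flat Connections

Let $G=\{g\in \mathrm{GL}(2,\mathbb R):\det g=\pm1\}$, and set
$$r=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad H=\tfrac12r,\quad H'=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
$$\mathsf e=H+\mathrm iH',\quad \mathsf f=\bar{\mathsf e},\quad \mathsf h=[\mathsf e,\mathsf f],\quad k_\theta=\exp(\mathrm i\theta\mathsf h/2)\in \mathrm{SO}(2).$$
As $2\times2$ matrices, $\mathsf{ef}=\frac12(1+\mathsf h)$, $\mathsf{fe}=\frac12(1-\mathsf h)$, $\mathsf h^2=1$ and $\bar{\mathsf h}=-\mathsf h$. In any representation, we call eigenvalues of $\mathsf h/2$ *weights* and eigenvalues of $H$ *levels*.

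Give $S_n=\mathrm{Sym}^n\mathbb R^2$ its standard inner product, so that $\mathrm{SU}(2)$ acts unitarily on its complexification. We write $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ for the operator, trace and Hilbert–Schmidt norms. For functions, $\|\cdot\|$ is the supremum of the operator norm.

Our surface double covers a closed non-orientable hyperbolic surface. Let $\hat\Gamma<G$ be the preimage of the holonomy group of the latter, and lift $\Gamma$ to $\hat\Gamma\cap\mathrm{SL}(2,\mathbb R)$. The manifold $Z=\hat\Gamma\backslash G$ is compact and *connected*. Let $\partial_X$ be the left-invariant vector field of $X$. Then $\partial:=\partial_H$ generates the geodesic flow $\phi_t$.

Let $E$ be a sum of tensor products of the $S_n$, and let $\mathcal E=\mathrm{End}(E_{\mathbb C})$. We assume that $-1$ acts on $E$ by a scalar, and denote the adjoint action on $\mathcal E$ by a dot.

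A *$1$-form* is a family of functions $B_X:Z\to\mathcal E$, linear in $X\in\mathrm{span}(H,H')$, with $B_X(zk)=k^{-1}\cdot B_{kXk^{-1}}(z)$ for $k\in \mathrm O(2)$. Define $2$-forms likewise, and put
$$\mathrm dB(X,X')=(\partial_X+X\cdot)B_{X'}-(\partial_{X'}+X'\cdot)B_X,\qquad (B\wedge B)(X,X')=[B_X,B_{X'}].$$
We identify a $2$-form with its value $\omega$ on $(H,H')$. Note that $\omega(zr)=-r\cdot\omega(z)$.

If $B$ is real and traceless and $\mathrm dB+B\wedge B=0$, then $\partial_X+X+B_X$ is a flat connection. Its holonomy is a representation $\Gamma\to\mathrm{SL}(E)$. For $B=0$ it is the restriction of $E$ to $\Gamma$.

### 2.2 Invariant Lines

An *invariant line of rate* $\lambda:Z\to\mathbb R$ is a continuous nowhere zero map $v:Z\to E$ with $(\partial+H+B_H)v=\lambda v$. Lines whose rates are everywhere distinct are linearly independent. We use the description of Anosov representations by dominated splittings [GW12, BPS19].

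**Fact 2.1.** *Suppose there are $d=\dim E$ invariant lines $v_i$ with continuous rates $\lambda_1>\dots>\lambda_d$ at every point. Then the holonomy is Borel Anosov. The ordered bases $(v_1,\dots,v_d)$ and $(v_d,\dots,v_1)$ give the limit flags of the forward and backward endpoints. In particular, the limit circle consists of the flags of the frames*
$$g(\theta)=k_\theta\,(v_1,\dots,v_d)(\hat\Gamma k_\theta).$$

If $-1$ acts trivially on $E$, then $g$ is a loop on $\mathbb S^1=\mathbb R/2\pi\mathbb Z$, which we call the *frame loop*.

The constants in the next lemma do not depend on the dimension.

**Lemma 2.2** (Invariant Graphs). *Let $\Lambda$ be Hermitian, and let $E_0$ be the eigenspace of an eigenvalue $\lambda$ at distance at least $\gamma$ from the others. Let $Q$ commute with $\Lambda$, with $\|Q\|\le\frac1{10}$. Let $R:Z\to\mathcal E$ be continuous, with $\|R\|\le\eta\le\frac1{100}$. Then there are continuous maps $\varphi:Z\to\mathrm{Hom}(E_0,E_0^\perp)$ and $R':Z\to\mathrm{End}(E_0)$, with $\|\varphi\|\le5\eta$ and $\|R'\|\le2\eta$, such that*
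$$\big(\partial+\Lambda+\gamma(Q+R)\big)\circ(1+\varphi)=(1+\varphi)\circ\big(\partial+\lambda+\gamma(Q+R')\big).$$
*They are unique, holomorphic in $(Q,R)$, real for real data, and zero if $R|_{E_0}=0$.*

*Proof.* In blocks, the identity says that $R'=R_{00}+R_{01}\varphi$ and
$$(\partial+\Lambda-\lambda)\varphi=\gamma\big[\varphi(Q_{00}+R')-(Q+R)_{11}\varphi-R_{10}\big].$$
Integrate along the past orbit where $\Lambda>\lambda$ and along the future orbit where $\Lambda<\lambda$. This inverts the operator on the left, with norm at most $2/\gamma$. The resulting map is a contraction of the ball $\|\varphi\|\le5\eta$, and its fixed point has the stated properties. ∎

## 3 Closed Forms with Prescribed Square

In this section and the next,
$$W=S_1\otimes S_n\cong S_{n+1}\oplus S_{n-1},\qquad E=W\otimes\mathbb R^2,$$
with trivial action on $\mathbb R^2$. The decomposition of $W$ is under $\mathrm{SL}(2,\mathbb R)$. Constants never depend on $n$.

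### 3.1 A Uniform Right Inverse

For $\psi\in L^1(Z\times\mathrm{SU}(2))$ and $\omega:Z\to\mathcal E$, put
$$\langle\psi,\omega\rangle=\int\psi(z,u)\,u\cdot\omega(z)\,dz\,du\in\mathcal E,$$
using invariant probability measures.

**Lemma 3.1.** *There is a compact set $\mathcal K\subset L^1(Z\times \mathrm{SU}(2))$, independent of $n$, and a linear map $\mathcal G$ from continuous $2$-forms to continuous $1$-forms, such that*
$$\mathrm d\mathcal G\omega=\omega,\qquad\|\mathcal G\omega\|\le\sup_{\psi\in\mathcal K}\|\langle\psi,\omega\rangle\|\le C\|\omega\|.$$
*The map $\mathcal G$ commutes with complex conjugation and with all $G$-equivariant linear maps of $\mathcal E$.*

*Proof.* The Hodge Laplacian on $2$-forms is $\Delta=-\partial_H^2-\partial_{H'}^2+(H\cdot)^2+(H'\cdot)^2$. An element $w$ of its kernel is constant on $Z$ and commutes with $\mathrm{SL}(2,\mathbb C)$. It therefore commutes with $r$, and $w(zr)=-r\cdot w(z)$ forces $w=0$.

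So $\Delta$ is invertible, and we take $\mathcal G=\mathrm d^*\Delta^{-1}$. If $w=\Delta^{-1}\omega$, the two components of $\mathcal G\omega$ are $(\partial_{H'}-H'\cdot)w$ and $(H\cdot{}-\partial_H)w$.

Put $\tilde w(z,u)=u\cdot w(z)$. Let $X_1,X_2$ be the fields $\partial_H,\partial_{H'}$ on $Z$, and let $X_3,X_4$ be the left-invariant fields of $\mathrm iH,\mathrm iH'$ on $\mathrm{SU}(2)$. Then $\mathcal L\tilde w=\tilde\omega$ for the *scalar* operator $\mathcal L=-\sum X_j^2$. Moreover $\|\mathcal G\omega\|\le C\max_j\|X_j\tilde w\|$.

The $X_j$ and their first brackets span the tangent spaces of the compact connected manifold $Z\times \mathrm{SU}(2)$. Rothschild and Stein [RS76] prove two facts for $1<p<\infty$. First, $\|X_jv\|_{L^p}+\|X_iX_jv\|_{L^p}\le C(\|\mathcal Lv\|_{L^p}+\|v\|_{L^p})$. Second, the $L^p$ norms of $v$ and the $X_jv$ control the $L^p$ Sobolev norm of $v$ of order $\frac12$.

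Since $\ker\mathcal L$ consists of the constants, for large $p$ it follows that
$$\|X_jv\|_{C^\alpha}\le C\|\mathcal Lv\|_{L^p}$$
for some $\alpha>0$. Hence $X_jv(y)=\int\kappa_{j,y}\,\mathcal Lv$, where $y\mapsto\kappa_{j,y}\in L^{p'}\subset L^1$ is continuous. Apply this to the entries of $\tilde w$, and let $\mathcal K$ be a fixed multiple of $\{\kappa_{j,y}\}$. ∎

Call a sequence $\omega_n:Z\to\mathcal E$ *negligible* if $\|\langle\psi_1\psi_2,\omega_n\rangle\|\to0$ for every $\psi_1\in C(Z)$ and every matrix coefficient $\psi_2$ of $\mathrm{SU}(2)$. Such products span a dense subspace of $L^1$. So for a *bounded* negligible sequence, $\|\langle\psi,\omega_n\rangle\|\to0$ uniformly on $\mathcal K$.

Let $b_0,\dots,b_n$ be the orthonormal weight basis of $S_n\otimes\mathbb C$, with $\mathsf eb_j=c_jb_{j+1}$ and $c_j=\sqrt{(j+1)(n-j)}$. Call a sequence of matrices $\mathrm{diag}(a_j)$ in this basis *weakly null* if the measures $\frac1n\sum a_j\delta_{j/n}$ have bounded variation and tend weakly to $0$.

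**Lemma 3.2.**

*(a) For $A\in\mathcal E$, we have $\|\langle\psi,A\rangle\|\le\|\psi\|_\infty\|A\|_1/n$.*

*(b) If the least absolute value of a weight occurring in $\omega_n$ tends to infinity, then $\omega_n$ is negligible.*

*(c) If $A_n$ is weakly null and $Y,x$ are fixed $2\times2$ matrices, then $Y\otimes A_n\otimes x$ is negligible.*

*Proof.* (a) Every irreducible summand of $E$ has dimension at least $n$. So the $\mathrm{SU}(2)$-average of a rank one orthogonal projection has norm at most $1/n$. Cauchy–Schwarz gives the claim for $A$ of rank one, and the singular value decomposition gives it in general.

(b) The function $\theta\mapsto\psi_2(uk_\theta)$ has bounded frequencies, so the integral vanishes for large $n$.

(c) Expanding $u\cdot Y$ in a basis reduces us to $\int\psi(u)\,u\cdot A_n\,du$ for smooth $\psi$. Let $E_{ij}$ denote matrix units, and put $\Phi(j)=n\int\psi(u)\,u\cdot E_{jj}\,du$. This is bounded, as in (a).

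Since $[\mathsf f,E_{j+1,j}]=c_j(E_{jj}-E_{j+1,j+1})$, integration by parts gives $\|\Phi(j)-\Phi(j+1)\|\le C/c_j$. Hence $\|\Phi(j)-\Phi(j')\|\le C\sqrt{|j-j'|/n}$. Thus $\Phi$ is equicontinuous in $j/n$, and a partition of unity on $[0,1]$ shows that $\frac1n\sum a_j\Phi(j)\to0$. ∎

### 3.2 Differentials and Shifts

We need bounded holomorphic differentials of high degree that spread out evenly and oscillate along every geodesic. We sum peak sections over a net, as in [Don96], with random coefficients, as in [SZ99].

**Lemma 3.3.** *For large $l$ there are smooth functions $q_l:Z\to\mathbb C$ with*
$$q_l(zk_\theta)=e^{-\mathrm il\theta}q_l(z),\qquad q_l(zr)=\overline{q_l(z)},\qquad\partial_{\mathsf e}q_l=0.\tag{3.1}$$
*They are uniformly bounded, $|q_l|^2\to1$ weakly, and $\sup_{z,\,|t|\le1}\big|\int_0^tq_l(\phi_sz)\,ds\big|\to0$.*

*Proof.* Let $p=(1,\mathrm i)/\sqrt2$, so that $\mathsf ep=0$. For $g\in\mathrm{SL}(2,\mathbb R)$ put $\kappa(g)=\langle gp,p\rangle^{-2l}$ and $\kappa(gr)=\overline{\kappa(g)}$. This function satisfies (3.1). Its modulus is $\cosh(\mathrm{dist}(o,go)/2)^{-2l}$, where $o$ is the base point of the hyperbolic plane.

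Choose $l$ points on the non-orientable surface that are $cl^{-1/2}$-separated and equidistribute as $l\to\infty$. Choose $g_i\in G$ over them, and put $\kappa_i(\hat\Gamma g)=\sum_{\gamma\in\hat\Gamma/\pm1}\kappa(g_i^{-1}\gamma g)$. The formula for $\kappa$ gives
$$\sum_i|\kappa_i|\le C,\qquad \sum_i|\nabla\kappa_i|\le Cl,\qquad\int_Z|\kappa_i|\le \frac Cl,\qquad\int_{-1}^1|\kappa_i(\phi_sz)|\,ds\le \frac C{\sqrt l}.$$
Also, $\sum|\kappa_i|^2$ tends weakly to a constant $c_0>0$.

Take $q=c_0^{-1/2}\sum\pm\kappa_i$ with independent random signs. It is bounded. For continuous $\psi$, the mean of $\int\psi|q|^2$ tends to $\int\psi$, and its variance is at most $C\sum_{i\neq j}|\int\psi\kappa_i\bar\kappa_j|^2\le C/l$.

An integral of $q$ along a segment of length at most $1$ has the form $\sum\pm a_i$, with $\sum|a_i|^2\le Cl^{-1/2}$. By Hoeffding's inequality, its modulus exceeds $l^{-1/8}$ with probability at most $4\exp(-cl^{1/4})$. By the gradient bound, it suffices to control polynomially many segments. A diagonal choice over a countable dense set of $\psi$ finishes the proof. ∎

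Fix $0<\delta<\frac14$ and put $L=\lfloor\sqrt n\rfloor$. Let $I$ be the set of multiples of $L$ in $[\delta n,(1-\delta)n]$. Split it into $I_1,\dots,I_4$ according to $k/L\bmod4$. For $k\in I$, define
$$t_k=\sqrt L\,\mathsf e^k/\|\mathsf e^k\|_2\in\mathrm{End}(S_n\otimes\mathbb C).$$
Then $\bar t_k=t_k^*$. Let $\chi_\pm$ be the projection onto the span of the $b_j$ with $\pm(2j/n-1)\in[\delta,1-\delta]$.

**Lemma 3.4.** *We have $\|\sum_{k\in I}a_kt_k\|\le C_\delta\max|a_k|$. For each $\nu$, the matrices $\sum_{k\in I_\nu}t_k^*t_k-\frac12\chi_-$ and $\sum_{k\in I_\nu}t_kt_k^*-\frac12\chi_+$ are weakly null.*

*Proof.* The probability distribution $p_k(j)=\|t_kb_j\|^2/L$ on $0\le j\le n-k$ is proportional to $\prod_{i=1}^k(j+i)(n-k-j+i)$. Its logarithm, as a function of real $j$, is symmetric about $(n-k)/2$. The second derivative is at most $-2\delta/n$ everywhere, and at least $-C_\delta/n$ on the middle half of the interval. Hence
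$$Lp_k(j)\le C_\delta\exp\!\big(-\delta\,(j-\tfrac{n-k}2)^2/n\big).$$
The entry of $t_k$ in position $(j+k,j)$ is $\sqrt{Lp_k(j)}$. The centres $(n\mp k)/2$ are $L/2$ apart, so $\sum_k t_k$ has bounded row and column sums. Schur's test gives the first claim.

The same bound shows that $t_k^*t_k$ and $t_kt_k^*$, each of trace $L$, concentrate at $j/n=\frac12(1-k/n)$ and $j/n=\frac12(1+k/n)$. As $I_\nu$ has spacing $4L$, the second claim is convergence of Riemann sums. ∎

### 3.3 Constructing the Forms

Let $x'=\left(\begin{smallmatrix}0&0\\0&1\end{smallmatrix}\right)$ and $x''=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. For $s,\tau\in\mathbb C$, put
$$\Upsilon=s^2x'^2+\tau^2x''^2=\mathrm{diag}(\tau^2,\ s^2+\tau^2).$$
Define a constant $1$-form with values in $\mathrm{End}(S_1\otimes S_n\otimes\mathbb C^2)$ by $\Xi_X=-2X\otimes1\otimes\Upsilon$. This is the slowing down described in Section 1.2.

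**Proposition 3.5.** *For each $\eta>0$ and large $n$, there are real, traceless, closed $1$-forms $B'$ and $B''$, with values in $\mathrm{End}(W)\otimes x'$ and $\mathrm{End}(W)\otimes x''$ respectively, such that $B_1=sB'+\tau B''$ satisfies the following, uniformly for $|s|,|\tau|\le2$.*

*(a) $\|B_1\|\le C_\eta$.*

*(b) $\sup_{z,\,|t|\le1}\|\int_0^t(B_1)_H(\phi_{t'}z)\,dt'\|\to0$ as $n\to\infty$.*

*(c) $\limsup_n\|\mathcal G(B_1\wedge B_1+\mathrm d\Xi)\|\le\eta$.*

*Proof.* Put $Y_1=Y_3=4\mathsf f$ and $Y_2=Y_4=\sqrt8\,\mathsf h$. For $k\in I_\nu$, the element $Y_\nu\otimes t_k$ of $\mathrm{End}(W_{\mathbb C})$ has weight $w_k\in\{k-1,k\}$. Let $T_k$ be its orthogonal projection to $\ker(\mathrm{ad}\,\mathsf e)$.

In weight $w>0$, the nonzero singular values of $\mathrm{ad}\,\mathsf e$ are at least $\sqrt{2w+2}$. Since $[\mathsf e,Y_\nu\otimes t_k]=[\mathsf e,Y_\nu]\otimes t_k$, we obtain $\|T_k-Y_\nu\otimes t_k\|_2^2\le CL/k$. Thus
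$$\sum_k\|T_k-Y_\nu\otimes t_k\|_2^2\le C_\delta,\qquad\sum_k\|T_k\|_2^2\le Cn.\tag{3.2}$$
Different weights are orthogonal, so Lemma 3.4 gives
$$\Big\|\sum a_kT_k\Big\|\le C_\delta\max|a_k|.\tag{3.3}$$

Define
$$B'_{\mathsf f}=\sum_{k\in I_1\cup I_2}q_{w_k+1}T_k\otimes x',\qquad B''_{\mathsf f}=\sum_{k\in I_3\cup I_4}q_{w_k+1}T_k\otimes x'',$$
and let $B'_{\mathsf e},B''_{\mathsf e}$ be their complex conjugates. The antiunitary map $T\mapsto r\cdot\bar T$ fixes $\mathsf e,\mathsf f,\mathsf h$, and hence fixes $T_k$. With (3.1), this gives the required $\mathrm O(2)$-equivariance.

The forms are closed because $\partial_{\mathsf e}q_l=0$ and $\mathsf e\cdot T_k=0$. They are traceless because $w_k\neq0$. Statements (a) and (b) follow from (3.3) and Lemma 3.3.

For (c), expand $(B_1\wedge B_1)(\mathsf e,\mathsf f)$. Terms involving two different indices have weight of absolute value at least $L-1$, so their sum is negligible. What remains is
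$$s^2\sum_{k\in I_1\cup I_2}|q_{w_k+1}|^2\,[\bar T_k,T_k]\otimes x'^2$$
and the analogous $\tau^2$ term.

Replacing $|q_l|^2$ by $1$ changes the integral against $\psi_1$ by $o(n)$ in trace norm, by (3.2) and Lemma 3.3. Replacing $T_k$ by $Y_\nu\otimes t_k$ then changes it by $O(\sqrt n)$. Both changes are negligible by Lemma 3.2(a). By Lemmas 3.4 and 3.2(c), up to a negligible error the sum of commutators is
$$8(\mathsf{ef}\otimes\chi_--\mathsf{fe}\otimes\chi_+)-4(1\otimes\chi_--1\otimes\chi_+)=4\,\mathsf h\otimes(\chi_-+\chi_+).$$

On the other hand, $\mathrm d\Xi(\mathsf e,\mathsf f)=-4\,\mathsf h\otimes1\otimes\Upsilon$. So $(B_1\wedge B_1+\mathrm d\Xi)(\mathsf e,\mathsf f)$ is a bounded negligible sequence plus the constant
$$A=-4\,\mathsf h\otimes(1-\chi_--\chi_+)\otimes\Upsilon.$$
Here $\|A\|\le32$ and $\|A\|_1\le C\delta n$ for large $n$, with $C$ independent of $\delta$.

By compactness, for each $\eta'>0$ every $\psi\in\mathcal K$ is within $\eta'$ in $L^1$ of a function bounded by some $C_{\eta'}$. Lemma 3.2(a) gives $\|\langle\psi,A\rangle\|\le32\eta'+CC_{\eta'}\delta$. Choosing first $\eta'$ and then $\delta$ small proves (c). ∎

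## 4 Borel Anosov Surface Groups

In this section, we correct the forms above to flat connections and compute their rates. Let $\sigma=2H\otimes1\in\mathrm{End}(S_1\otimes S_n)$. It has eigenvalues $\pm1$ and commutes with the action of $H$.

### 4.1 The Flat Connections

**Proposition 4.1** (Normal Form). *For each $\eta>0$ there is $\epsilon_0>0$ with the following property. For each $0<\epsilon\le\epsilon_0$ and all sufficiently large $n$, there are traceless $1$-forms $B$ with $\mathrm dB+B\wedge B=0$, and continuous maps $U:Z\to\mathrm{GL}(E_{\mathbb C})$, such that*
$$U^{-1}\circ(\partial+H+B_H)\circ U=\partial+H+\epsilon^2(-\sigma\otimes\Upsilon+R),\qquad\|R\|\le\eta.$$
*The objects $B,U,R$ are holomorphic in $|s|,|\tau|<2$ and real for real parameters. Conjugation by $1\otimes\mathrm{diag}(-1,1)$ replaces $\tau$ by $-\tau$. For $\tau=0$, the maps $B$, $U-1$ and $R$ take values in $\mathrm{End}(W_{\mathbb C})\otimes x'$. For $s=\tau=0$, we have $B=0$.*

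*Proof.* Apply Proposition 3.5 with $\eta/4$. By Lemma 3.1, for $\epsilon$ below a threshold independent of $n$, the map
$$B\longmapsto\epsilon B_1+\epsilon^2\Xi-\mathcal G(B\wedge B+\epsilon^2\mathrm d\Xi)$$
is a contraction on a ball of radius $O_\eta(\epsilon)$. Its fixed point satisfies $\mathrm dB+B\wedge B=0$ and is smooth by elliptic regularity. Also $B=\epsilon B_1+O_\eta(\epsilon^2)$. Substituting this back and using Proposition 3.5(c), we get
$$\|B-\epsilon B_1-\epsilon^2\Xi\|\le\tfrac12\eta\epsilon^2\tag{4.1}$$
for small $\epsilon$ and large $n$.

It remains to remove $b=\epsilon(B_1)_H$. Define
$$u(z)=\int_{\mathbb R}\int_0^{2\pi}\frac{e^{\mathrm i\theta H}\,b(\phi_{-t}z)\,e^{-\mathrm i\theta H}}{e^{t/2}-e^{-t/2-\mathrm i\theta}}\,\frac{d\theta}{2\pi}\,dt.$$
The scalar kernel is integrable. It equals $\sum_{\nu\ge0}e^{-(\nu+1/2)t-\mathrm i\nu\theta}$ for $t>0$, and $-\sum_{\nu<0}e^{-(\nu+1/2)t-\mathrm i\nu\theta}$ for $t<0$. As $\mathrm{ad}\,H$ has integer eigenvalues, $u$ is the unique bounded solution of
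$$\partial u+[H,u]+\tfrac12u=b.$$

The matrices $e^{\mathrm i\theta H}$ are unitary. Approximating the kernel in $L^1$ by step functions and using Proposition 3.5(a),(b), we find that $\|u\|\to0$ as $n\to\infty$. For $U=1-u$,
$$U^{-1}\circ(\partial+H+B_H)\circ U=\partial+H+U^{-1}\big(B_H-b+\tfrac12u-B_Hu\big).$$
Now use (4.1) and $\Xi_H=-\sigma\otimes\Upsilon$. Every step respects the stated dependence on the parameters. ∎

### 4.2 The Rates

From now on $\eta=10^{-6}$, $\epsilon\le\min(\epsilon_0,\frac1{10})$, and $n$ is large. Write $E=W\oplus V$, where $V$ is the second copy of $W$. For real parameters, let $\beta_{s,\tau}$ be the holonomy. Then $\beta_{s,0}$ is the sum of the Fuchsian representation $W$ and a representation $\beta_s:\Gamma\to\mathrm{SL}(V)$.

The joint eigenspaces of $H$ and $\sigma$ on $W$ are lines. The level space $W_\mu$ is a plane, except at the top level, where $\sigma=1$, and at the bottom level, where $\sigma=-1$. Let $\mathscr L_\mu^\pm$ be the set of lines in $W_\mu$ of slope at most $\frac1{100}$ over the $\pm1$-eigenline of $\sigma$.

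**Proposition 4.2.** *Let $s,\tau$ be real with $|s-1|,|\tau|\le\frac1{50}$. Each joint eigenvalue $(\mu,\pm1)$ of $(H,\sigma)$ gives the following invariant lines of $\beta_{s,\tau}$.*

*(a) A **$V$-line**, continuous in $(s,\tau)$ and contained in $V$ when $\tau=0$. Its rate is within $2\eta\epsilon^2$ of $\mu\mp\epsilon^2(s^2+\tau^2)$. The $s$-derivative of the rate has sign $\mp$ everywhere.*

*(b) For $\tau\ne0$, a **$W$-line**, with rate within $\epsilon^2\tau^2/100$ of $\mu\mp\epsilon^2\tau^2$. It has the form $\Phi w$, where $w(z)$ spans a line of $\mathscr L^\pm_\mu$, and $\Phi:Z\to\mathrm{Hom}(W_\mu,E)$ tends uniformly to the inclusion as $\tau\to0$.*

*Proof.* Take $\Lambda=H-\epsilon^2\sigma\otimes x'$, $\gamma=\epsilon^2$ and $Q=-\sigma\otimes(\Upsilon-x')$. For complex parameters with $|s-1|,|\tau|\le\frac1{25}$, we have $\|Q\|\le\frac1{10}$. The eigenspaces of $\Lambda$ are the $W_\mu$ and the joint eigenlines in $V$. Apply Lemma 2.2 to each of them.

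For a line in $V$ this gives (a), since Cauchy's estimate gives $|\partial_sR'|\le100\eta$.

For $W_\mu$, put $\Phi=U(1+\varphi)$. At $\tau=0$ it is the inclusion and $R'=0$. Also $R'$ is even in $\tau$, by the symmetry in Proposition 4.1. The Schwarz lemma therefore gives
$$\|R'\|\le2\eta\cdot25^2|\tau|^2=|\tau|^2/800.$$
The induced operator on $W_\mu$ is $\partial+\mu+\epsilon^2(-\tau^2\sigma+R')$. A second application of Lemma 2.2, with $\gamma=\epsilon^2\tau^2$ and $Q=0$, gives (b). ∎

*Proof of Theorem 1.3.* By Proposition 4.2(a) and Fact 2.1, the representation $\beta_1$ of dimension $2n+2$ is Borel Anosov. The path $\beta_s$, $0\le s\le1$, joins it to the reducible representation $S_{n+1}\oplus S_{n-1}$. Hitchin representations fill connected components and are irreducible [Lab06], so $\beta_1$ is not Hitchin. ∎

### 4.3 A Complex Transverse Flag

Let $n$ be odd, and let $g_V$ be the frame loop of $\beta_1$, written in a fixed basis of $V$.

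**Lemma 4.3.** *There is a complex matrix $M_0$ such that all leading principal minors of $M_0g_V(\theta)$ are nonzero for all $\theta$.*

*Proof.* Fix $i<\dim V$. The rates of $\beta_1$ satisfy
$$\lambda_j-\lambda_{j+1}\ge\epsilon^2,\qquad\lambda_j-\lambda_{j+2}\ge1-\epsilon^2/2.$$
So on $\bigwedge^iV$ the second rate is at least $\epsilon^2$ below the first, and all others are at least $1-\epsilon^2/2$ below the first.

Let $|\theta-\theta_0|\le e^{-T}$. Seen from $k_{\theta_0}\exp(TH)$, the boundary point $\theta$ stays a definite angle away from the backward direction. By transversality and compactness of $Z$, its limit $i$-plane is the graph of a uniformly bounded map from the first $i$ invariant lines to the others. Transporting back, its Plücker vector is proportional to
$$\omega_0+t\,\omega_1+O(\varrho),\qquad|t|\le Ce^{-\epsilon^2T},\quad\varrho=e^{-(1-\epsilon^2/2)T}.$$
Here $\omega_0,\omega_1$ depend only on $\theta_0$, and in this proof constants may depend on $n$. Hence the whole curve of unit Plücker vectors is covered by $J\le Ce^{T}e^{-\epsilon^2T}/\varrho$ balls of radius $\varrho$ centred on the curve. Note that $J\varrho^2\le Ce^{-\epsilon^2T/2}\to0$.

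Let $M_0$ be a standard complex Gaussian matrix. Up to a nonzero factor, the $i$-th minor is a linear function of the unit Plücker vector. At each centre, the squared modulus of this function is a product of independent Gamma variables of shapes $1,\dots,i$. So its modulus is $O(\varrho)$ with probability $O(\varrho^2)$.

On any event $\|M_0\|\le C'$, the minor therefore vanishes somewhere on the curve with probability $O(J\varrho^2)$. Letting $T\to\infty$ shows that almost every $M_0$ works. ∎

## 5 Common Transverse Flags

The *compression* of a matrix to a subspace is its restriction followed by orthogonal projection. If $F$ is a full flag and $Mg(\theta)$ has invertible compression to every $F^i$ for all $\theta$, then the subspaces $M^{-1}((F^i)^\perp)$ form a flag transverse to all the flags $g(\theta)F$.

The *pivots* of a block matrix are the diagonal blocks produced by block Gaussian elimination. Consider the sum of the first $j-1$ blocks and a subspace $N$ of the $j$-th. If the earlier pivots are invertible, the compression to this sum is invertible exactly when the compression of the $j$-th pivot to $N$ is.

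A real matrix $A$ is *accretive* if $\langle Av,v\rangle>0$ for all $v\ne0$. Compressions and pivots of accretive matrices are accretive, hence invertible.

Identify $\mathbb R^4$ with $\mathbb H=\mathbb C\oplus\mathbf j\mathbb C$, with quaternions acting on the left. A quaternion is accretive if its real part is positive, and skew if it is imaginary.

### 5.1 Symmetric Powers

Let $a\geq1$, and write $S_{2a}$ in a basis ordered by the levels $a,a-1,\dots,-a$. Call $M\in\mathrm{GL}(S_{2a}\otimes\mathbb R^4)$ *admissible* if all the $4\times4$ pivots of $M(k_\theta\otimes1)$ exist and are accretive, for all $\theta$.

**Lemma 5.1.** *Admissible matrices exist.*

*Proof.* Choose $c\in\mathrm{SL}(2,\mathbb C)$ with $ck_\theta=e^{\mathrm i\theta H}c$ and $c_{11}=1$. Then $c_{21}\neq0$. We have $ck_\theta=L_\theta e^{\mathrm i\theta H}U$, with $U$ upper unipotent and $L_\theta$ lower unipotent with entry $c_{21}e^{-\mathrm i\theta}$.

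Let these matrices act on $S_{2a}\otimes\mathbb C$. Take $M=(\mathbf j+tX)c$, where $X$ is a complex matrix and $t>0$ is small. Since $\mathbf jL_\theta=\bar L_\theta\mathbf j$, the pivot at level $\mu$ is
$$\mathbf je^{\mathrm i\mu\theta}+t\,f_\mu(\theta)+O(t^2),\qquad f_\mu=(\bar L_\theta^{-1}XL_\theta)_{\mu\mu}\,e^{\mathrm i\mu\theta}.$$
It suffices to make every $\mathrm{Re}f_\mu$ positive.

The matrix unit $E_{\alpha\beta}$ contributes to $f_\mu$ a nonzero multiple of $e^{\mathrm i(\alpha+\beta-\mu)\theta}$ if $\beta\le\mu\le\alpha$, and nothing otherwise. So $X_\nu=E_{\max(\nu,0),\min(\nu,0)}$ contributes a nonzero constant at level $\nu$ and affects only the levels between $0$ and $\nu$. Take $X=\sum z_\nu X_\nu$, choosing $z_\nu\in\mathbb C$ in order of decreasing $|\nu|$ so that $\mathrm{Re}f_\nu>0$. ∎

### 5.2 Absorbing a Loop

Let $M$ be a direct sum of $N$ admissible matrices, acting on $S_{2a}\otimes\mathbb R^{4N}$, and put $A(\theta)=M(k_\theta\otimes1)$.

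A *forward cut at level $\mu$* is the subspace spanned by all higher levels and an initial segment, possibly empty, of the $4N$ coordinates of level $\mu$. A *backward cut* uses a final segment. The compression of $A(\theta)$ to any cut $c$ is invertible. Let $\Pi_c(\theta)$ be the projection onto $A(\theta)c$ along $c^\perp$.

**Lemma 5.2** (Absorption). *Let $g:\mathbb S^1\to\mathrm{GL}(q,\mathbb R)$ be nullhomotopic. For all large $N$ there are $M$ as above and real matrices $x,y,C$ such that*
$$C_c(\theta):=(C-x\,\Pi_c(\theta)\,y)\,g(\theta)$$
*is accretive for every cut at a level $|\mu|<a$, and invertible for every forward cut at level $-a$.*

*Proof.* **Step 1: Density.** Take $N=1$, and let $\Pi_i$ correspond to the top $i$ levels, $1\le i\le2a$. Let $\mathcal C\subset C(\mathbb S^1,\mathbb C^{2a})$ be the closed span of the functions $(\ell(\Pi_i(\theta)))_i$. Here $M$ ranges over admissible matrices, and $\ell$ over linear functionals with $\ell(1)=0$. We claim that $\mathcal C$ is the whole space.

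For $\gamma\in G$, write $\gamma k_\theta=k_{\gamma\theta}b$ with $b$ upper triangular. The diagonal entry of $b$ at level $\mu$ has sign $(\det\gamma)^{a-\mu}$. So $M\gamma$ or $rM\gamma$ is admissible, and its projections are constant conjugates of the $\Pi_i(\gamma\theta)$. Hence $\mathcal C$ is $G$-invariant.

Let $\mathcal C_l=\{v:ve^{\mathrm il\theta}\in\mathcal C\}$. By rotation invariance, $\mathcal C$ contains the Fourier components of its elements. The vector fields $e^{\pm\mathrm i\theta}\partial_\theta$ give $\mathcal C_l\subset\mathcal C_{l\pm1}$ for $l\neq0$, and $r$ gives $\mathcal C_l=\mathcal C_{-l}$.

So if the claim fails, some nontrivial combination $T=\sum c_i\Pi_i(\theta)$ is constant modulo scalars. Its trace is constant, so $T$ is constant. It acts by $\sum c_i$ on the images of the $\Pi_1(\theta)$, and these span the whole space because $S_{2a}$ is irreducible. Thus $T$ is scalar. Its eigenvalues are the sums $c_i+\dots+c_{2a}$ and $0$, so all the $c_i$ vanish. This contradiction proves the claim.

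Every functional is a sum of rank one functionals. Consequently, for any continuous real $q\times q$ matrix function $f$, there is a finite collection of blocks, with matrices $x,y$, such that $xy=0$ and $x\Pi_iy$ is as close as we like to $f$ for all $1\le i\le2a$.

**Step 2: Following the homotopy.** Choose a piecewise linear path $p_t$ of loops in $\mathrm{GL}(q,\mathbb R)$, with vertices at $t=j/J$, from $p_0=g^{-1}$ to a constant $p_1=C$. For each $j$, take a collection of blocks approximating $p_{j/J}-p_{(j-1)/J}$ within $\eta'/J$. Replace each collection by $J'$ consecutive copies of itself, with $x$ divided by $J'$, and list the copies in order of increasing $j$.

A cut passes through the interior of at most one copy, and that copy contributes $O(1/J')$. For a cut at a level $|\mu|<a$, every other copy contributes its share of $p_1-p_0$. So $C-x\Pi_cy$ is within $\eta'+O(1/J')$ of $g^{-1}$.

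For a forward cut at level $-a$, the completed copies contribute $xy=0$. So $C-x\Pi_cy$ is equally close to some $p_t$. Take $\eta'$ small and $J'$ large. To increase $N$, append blocks with $x=y=0$. ∎

### 5.3 Mixing

Absorbing one loop uses many blocks. The next lemma shows that one absorbed copy then suffices for any number of skew ones.

**Lemma 5.3** (Mixing). *For each $N$ there is a nonempty open set of full real flags $F$ in $\mathbb H^N$ with the following property. If $D_1\in\mathrm{GL}(4,\mathbb R)$ is accretive and $\zeta\ne0$ is an imaginary quaternion, then $D=D_1\oplus\zeta\oplus\dots\oplus\zeta$ has invertible compression to every $F^i$.*

*Proof.* Suppose $v\in F^i$ and $Dv\perp F^i$. Then $0=\langle Dv,v\rangle=\langle D_1v_1,v_1\rangle$, so $v_1=0$. It therefore suffices that no unit vector $v\in F^i$ with $v_1=0$ satisfies $\zeta v\perp F^i$ for a unit imaginary $\zeta$. By compactness, this is an open condition on $F$.

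For an example, put $u_k=e_k+e_{k+1}$ for $k<N$, and $u_N=e_N$. Let $F$ refine the chain $u_1\mathbb H\subset u_1\mathbb H+u_2\mathbb H\subset\cdots$. Write $v=\sum u_kw_k$, and let $k$ be least with $w_k\neq0$. Since $v_1=0$, we have $k\ge2$, so $u_{k-1}\mathbb H\subset F^i$. Orthogonality to this subspace gives $0=\zeta(v_{k-1}+v_k)=\zeta w_k$, a contradiction. ∎

## 6 Borel Anosov Free Products

In this section, we assemble the pieces.

*Proof of Theorem 1.2.* Take $n=2a-1$, with $a\geq4$ even and so large that Section 4 applies both to $(\epsilon,n)$ and to $(\epsilon/2,n-2)$. Then $\dim V=4a$ and $\dim E=8a$. Write $\beta'_s$ for the representations of dimension $4(a-1)$ coming from the second pair.

**Step 1: Adjusting the dimension.** Let $V'$ be the sum of an even number $2m'$ of representations $\beta_s'$, with distinct $s\in[1,1.01]$, and at most one of the Fuchsian representations $S_0$, $S_6$. Then
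$$\dim V'\in8(a-1)m'+\{0,1,7\}.$$
Since $a-1$ is prime to $4a$, finitely many choices of $V'$ realize all classes modulo $32a$ that are $0$ or $\pm1$ modulo $8$. So it suffices to fix $V'$ and treat $d=\dim V'+32aN$ for all large $N$.

By Proposition 4.2(a), the rates of $V'$ are everywhere distinct. They lie within $\epsilon^2/3$ of integers in $[1-a,a-1]$. Let $g_{V'}$ be the frame loop of $V'$, and consider
$$g=(g_V\otimes1_4)\oplus g_{V'}\quad\text{on}\quad E'=(V\otimes\mathbb R^4)\oplus V'.$$

This loop is nullhomotopic. Indeed, its class in $\pi_1\mathrm{GL}(E')=\mathbb Z/2$ is additive over summands. The loop $g_V$ occurs four times. The loops of the $\beta'_s$ are mutually homotopic and even in number. Finally, $S_6$ contributes $1+2+3\equiv0$.

Apply Lemma 5.2 to $g$. For each large $N$ we obtain $M,x,y,C$. Put $m=4N$.

**Step 2: The representation.** For $1<s_1<\dots<s_m\le1.01$ and $\tau>0$, let
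$$\Psi=V'\oplus\bigoplus_{j=1}^m\beta_{s_j,\,2^{-j}\tau},\qquad\text{acting on}\quad\mathbb R^d=V'\oplus\big((W\oplus V)\otimes\mathbb R^m\big).$$
Once the $s_j$ are chosen, take $\tau$ small. By Proposition 4.2, all $d$ rates are then everywhere distinct, so $\Psi$ is Borel Anosov.

List the invariant lines by decreasing rate. The order does not depend on the parameters, and it has three features.

- The $m$ copies of a given $V$-line are consecutive, in forward or backward order of $j$.
- Among the $W$-lines of level $\mu$, those with $\sigma=-1$ come first, in forward order. Those with $\sigma=1$ come later, in backward order.
- The list begins with the $W$-lines of level $a$ and ends with those of level $-a$.

A *model flag* at $\theta$ is obtained by taking the following lines in this order. For $V'$, take the columns of $g_{V'}(\theta)$. For the $V$-lines, take the columns of $g_V(\theta)\otimes1_m$. For the $W$-line of type $(\mu,\pm1)$ in copy $j$, take $k_\theta\ell\otimes e_j$, where $\ell\in\mathscr L_\mu^\pm$ is arbitrary and may depend on $j$.

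The model flags form a compact set $\mathcal M$. If the $s_j$ are close to $1$ and $\tau$ is small, Proposition 4.2 places the limit circle of $\Psi$ in any given neighbourhood of $\mathcal M$. Transversality is an open condition, so (a) follows once we find a flag transverse to all of $\mathcal M$.

**Step 3: Splitting the model flags.** Write $\mathbb R^d=E_1\oplus E_2$, where
$$E_1=(S_{2a}\otimes\mathbb R^m)\oplus(V\otimes\mathbb R^m)\oplus V',\qquad E_2=S_{2a-2}\otimes\mathbb R^m.$$
For $|\mu|<a$, the plane $W_\mu$ is the orthogonal sum of a line in $S_{2a}$ and a line in $S_{2a-2}$. At least one of these is not in $\mathscr L_\mu^-$. Call it $\ell_\mu^+$, and call the other $\ell^-_\mu$. Define $\xi(\theta)$ like a model flag, but using the lines $\ell_\mu^\pm$. Then $\xi(\theta)$ is a fixed shuffle of flags $\xi_1(\theta)$ in $E_1$ and $\xi_2(\theta)$ in $E_2$.

Compare a subspace of a model flag with the corresponding subspace of $\xi(\theta)$. They differ at most at one level $\mu$, where some lines $k_\theta\ell_\mu^-\otimes e_j$ are replaced by graphs of maps to $k_\theta\ell_\mu^+\otimes e_j$. So they have the same intersection with the summand $E_i$ containing $\ell_\mu^+\otimes\mathbb R^m$, and the same projection to the other summand.

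It follows that if $F_i$ is transverse to the loop $\xi_i$ for $i=1,2$, then the reverse shuffle of $F_1$ and $F_2$ is transverse to all of $\mathcal M$.

Lemma 5.1, applied to $S_{2a-2}$, provides $F_2$, because a direct sum of accretive pivots is accretive.

**Step 4: The flag $F_1$.** Choose two transverse flags in the open set of Lemma 5.3. Some $b\in\mathrm{GL}(m,\mathbb R)$ sends the forward and backward coordinate flags to them. We may apply $1\otimes b$ to the summand $V\otimes\mathbb R^m$, since this commutes with $g_V\otimes1_m$.

Now regroup $E_1=(S_{2a}\otimes\mathbb R^m)\oplus E'\oplus(V\otimes\mathbb H^{N-1})$. Then $\xi_1(\theta)=\mathbf g(\theta)F$ for a fixed flag $F$, where
$$\mathbf g=(k_\theta\otimes1)\oplus g\oplus(g_V\otimes1).$$
With $M_0$ from Lemma 4.3 acting on each copy of $V\otimes\mathbb H$, set
$$\mathbf M=\begin{pmatrix}M&y&0\\xM&C&0\\0&0&\mathbf jM_0\end{pmatrix}.$$

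Each subspace of $F$ has the form $c\oplus P$, where $c$ is a forward or backward cut and $P$ lies in the last two summands. The compression of $\mathbf{Mg}(\theta)$ to $c$ is invertible. Its Schur complement in the compression to $c\oplus P$ is the compression to $P$ of
$$C_c(\theta)\oplus\big(\mathbf jM_0g_V(\theta)\big)^{\oplus(N-1)}.\tag{6.1}$$
We check that this compression is invertible in each of three cases.

- If $c$ does not contain the whole top level, then $P=0$.
- If $c$ meets the bottom level, it is a forward cut and $P$ is everything. Then (6.1) is invertible by Lemma 5.2.
- Otherwise $c$ is a cut at a level $|\mu|<a$, and $C_c(\theta)$ is accretive. Divide (6.1) into blocks in the order of $F$, with one block of size $m$ for each column of $g_V$ and one of size $1$ for each column of $g_{V'}$. The pivots of size $1$ are positive. Those of size $m$ are $D_1\oplus\zeta\oplus\dots\oplus\zeta$, with $D_1$ accretive and $\zeta\in\mathbf j\mathbb C^*$. So Lemma 5.3 applies.

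This produces $F_1$ and proves (a).

**Step 5: The free product.** The flags transverse to the limit circle $\Lambda$ of $\Psi$ form a nonempty open set. Choose two transverse flags in it, and a loxodromic element $\gamma\in\mathrm{SL}(d,\mathbb R)$ having them as attracting and repelling flags. For large $k$, the circle $\gamma^k\Lambda$ lies near the attracting flag, so each of its points is transverse to each point of $\Lambda$.

Dey–Kapovich–Leeb [DKL19, Theorem 1.3] prove that residually finite Anosov subgroups with mutually transverse limit sets have finite index subgroups that generate an Anosov free product. Applying this to $\Psi(\Gamma)$ and $\gamma^k\Psi(\Gamma)\gamma^{-k}$ proves (b). ∎

## 7 Transverse Spheres of Maximal Dimension

The bundle argument below is that of Friedland–Robbin–Sylvester [FRS84] for families of matrices with simple eigenvalues. The use of nullhomotopies to test maximality is an observation of Dey, recorded in [ER25].

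*Proof of Theorem 1.4.* Transverse circles exist for all $d$. We have $\mathfrak n(d)>1$ only when $d\in\{8k-1,8k,8k+1\}$. In that case $\mathfrak n(d)=\rho(4k)-1$, and [ER25] constructs a transverse sphere of this dimension.

Let $\mathcal P$ be the space of transverse pairs of flags. Call a map $\mathbb S^N\to\mathcal P$ *odd* if it intertwines the antipodal map with the swap. We claim that an odd map exists only if $N\le\mathfrak n(d)$. We may assume $N\geq2$.

A pair $(F,F')$ splits $\mathbb R^d$ into the lines $L_i=F^i\cap F'^{\,d+1-i}$. Along an odd map, $L_i(-x)=L_{d+1-i}(x)$. These line bundles are trivial on $\mathbb S^N$, so we may choose unit sections $v_i$.

The vectors $v_i(x)\pm v_i(-x)$ for $i\le d/2$, together with the middle section when $d$ is odd, form a basis of $\mathbb R^d$. Of these vectors, $m\in\{\lfloor d/2\rfloor,\lceil d/2\rceil\}$ are odd functions of $x$ and the rest are even. Hence $m$ times the tautological line bundle on $\mathbb{RP}^N$ is stably trivial. By Adams's computation of $\mathrm{KO}(\mathbb{RP}^N)$ [Ada62], this forces $N<\rho(m)$, which proves the claim.

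A transverse sphere $\xi:\mathbb S^N\to\mathrm{Flag}(\mathbb R^d)$ gives the odd map $x\mapsto(\xi(x),\xi(-x))$. Therefore $N\le\mathfrak n(d)$.

If $\xi$ is not maximally transverse, it lies in an open Schubert cell and is nullhomotopic. The projection $\mathcal P\to\mathrm{Flag}(\mathbb R^d)$ is a bundle with contractible fibres, so the odd map is nullhomotopic too. Extend it over one hemisphere of $\mathbb S^{N+1}$, and over the other by symmetry. The claim then gives $N+1\le\mathfrak n(d)$. ∎

## 8 Further Questions

**Question 8.1.** Does Theorem 1.2 hold for every $d\ge7$ with $d\equiv0,\pm1\bmod8$?

**Question 8.2.** Is there a one-ended Borel Anosov subgroup of some $\mathrm{SL}(d,\mathbb R)$ that is not virtually a surface group? By Theorem 1.4, its boundary could contain no sphere of dimension greater than $\mathfrak n(d)$.

## References

[Ada62] J. F. Adams, Vector fields on spheres, *Ann. of Math.* 75 (1962).

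[BPS19] J. Bochi, R. Potrie, A. Sambarino, Anosov representations and dominated splittings, *J. Eur. Math. Soc.* 21 (2019).

[CT20] R. Canary, K. Tsouvalas, Topological restrictions on Anosov representations, *J. Topol.* 13 (2020).

[Dey25] S. Dey, On Borel Anosov subgroups of $\mathrm{SL}(d,\mathbb R)$, *Geom. Topol.* 29 (2025).

[DKL19] S. Dey, M. Kapovich, B. Leeb, A combination theorem for Anosov subgroups, *Math. Z.* 293 (2019).

[Don96] S. K. Donaldson, Symplectic submanifolds and almost-complex geometry, *J. Differential Geom.* 44 (1996).

[ER25] P. Evans, J. M. Riestenberg, Transverse spheres in flag manifolds, arXiv:2507.19306.

[FRS84] S. Friedland, J. Robbin, J. Sylvester, On the crossing rule, *Comm. Pure Appl. Math.* 37 (1984).

[GW12] O. Guichard, A. Wienhard, Anosov representations: domains of discontinuity and applications, *Invent. Math.* 190 (2012).

[KN] F. Kassel, A. Nolte, Topological aspects of Anosov representations, arXiv:2612.51195.

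[Lab06] F. Labourie, Anosov flows, surface groups and curves in projective space, *Invent. Math.* 165 (2006).

[Nas54] J. Nash, $C^1$ isometric imbeddings, *Ann. of Math.* 60 (1954).

[RS76] L. P. Rothschild, E. M. Stein, Hypoelliptic differential operators and nilpotent groups, *Acta Math.* 137 (1976).

[SZ99] B. Shiffman, S. Zelditch, Distribution of zeros of random and quantum chaotic sections of positive line bundles, *Comm. Math. Phys.* 200 (1999).

[Tso20] K. Tsouvalas, On Borel Anosov representations in even dimensions, *Comment. Math. Helv.* 95 (2020).

[YZ26] Z. Yao, J. Zhang, Non-Hitchin Borel Anosov representations from surface groups to $\mathrm{SL}_{3k}\mathbb R$, arXiv:2609.12809.
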